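# On the central zeros of automorphic $L$-functions of large prime level

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove a non-vanishing theorem of density one for self-dual $L$-functions of arbitrarily high degree and large prime level. They are the standard $L$-functions, of degree $2n$, of forms of level $q$ on a definite unitary group in $n$ variables. On average over $A$ consecutive weights, the proportion that have sign $+1$ and vanish at the centre is $O(A^{-1/2})+o(1)$ as $q\to\infty$. No relation is imposed between $A$ and $q$. The proof uses no mollifier: it counts zeros of $q$-adic power series at all the primes above the level at once, by the product formula.

## 1 Introduction

Behind the work of Kowalski and Michel [KM] lies the conjecture of Brumer [Br] and Murty [Mu]: almost all forms of large level should have the least order of central vanishing that their sign allows. Analytic methods give a fixed proportion. Among even newforms of weight 2 and prime level, the central value is non-zero for $1/3$ by [KM], for $1/2$ by [IS], and for $9/16$ under the generalized Riemann hypothesis [ILS].

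We reach the proportion one for even forms of prime level, in every degree $2n$, in families on unitary groups. The weight must tend to infinity, but it may do so as slowly as one likes.

Let $K\subset\mathbf C$ be an imaginary quadratic field with quadratic character $\kappa$. Let $V$ be a positive definite hermitian space of dimension $n\ge1$ over $K$, and $G=U(V)$. We fix:

- a unitary Hecke character $\mu$ of $K$ with $\mu|_{\mathbf A^\times}=\kappa^n$ and $\mu_\infty(z)=(z/|z|)^t$;
- an irreducible representation $\sigma$ of $G(\mathbf R)$ whose highest weight $k_1\ge\dots\ge k_n$ satisfies
$$2k_n+t\ge n;\tag{1}$$
- a compact open subgroup $U=\prod U_v$ of $G(\mathbf A_f)$;
- a prime $\ell$ split in $K$ such that some supercuspidal representation of $G(\mathbf Q_\ell)\simeq GL_n(\mathbf Q_\ell)$ has a $U_\ell$-fixed vector.

All constants may depend on these data. The letter $q$ denotes a large prime split in $K$, and $U(q)\subset U$ is the principal congruence subgroup.

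For $a\ge0$, let $\mathcal A(q,a)$ be the space of automorphic forms of level $U(q)$ and weight $\sigma\otimes\det^a$ that are supercuspidal at $\ell$. A form of a given weight is a $G(\mathbf R)$-map from that representation to the smooth functions on $G(\mathbf Q)\backslash G(\mathbf A)$. Choose a basis $\mathcal F(q,a)$ in which each $f$ generates an irreducible representation $\pi_f$. It has $\asymp q^{n^2}$ elements.

Let $L(f,s)=L(s,\pi_f\times\mu)$ be the standard $L$-function. It has degree $2n$ over $\mathbf Q$, centre $1/2$, and sign $\varepsilon_f=\pm1$. Put
$$\beta(q,a)=\frac{|\{f\in\mathcal F(q,a):\ \varepsilon_f=+1,\ L(f,1/2)=0\}|}{|\mathcal F(q,a)|}.$$

**Theorem 1.1** *There is a constant $C$ such that, as $q\to\infty$, uniformly for integers $A\ge1$,*
$$\frac1A\sum_{a=1}^A\beta(q,a)\le \frac{C}{\sqrt A}+o(1).$$

So the exceptional forms have density zero when $q$ and $A$ tend to infinity in any manner. Also, for each $\epsilon>0$ there is a fixed finite set of weights which contains, for every large $q$, a weight with $\beta(q,a)<\epsilon$.

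The theorem combines two statements about twists. Let $\mathcal X_a$ be the finite set of automorphic characters of $U(1)$ of weight $a$ and conductor dividing $q$. In §2.2 we define a Galois orbit $\mathcal W\subset\mathcal X_1$. Write $L^*$ for the $L$-function without its factors at $q$ and at a fixed finite set $S_0$ of bad primes.

**Theorem 1.2** *There is a constant $C$ such that, for every large $q$ and every $f\in\mathcal F(q,0)$ with $L^*(f,1/2)\ne0$,*
$$\frac1{|\mathcal W|}\sum_{\omega\in\mathcal W}|\{a\ge1:\ L(f\otimes\omega^a,1/2)=0\}|\le C.$$

**Theorem 1.3** *For each $q$ let $H$ be a subgroup of $\mathcal X_0$, of index bounded independently of $q$. For all $f\in\mathcal F(q,0)$ with $\varepsilon_f=+1$, apart from $o(q^{n^2})$ exceptions, there is $\chi\in H$ with $L^*(f\otimes\chi,1/2)\neq0$.*

Density one is classical for the twists of a *fixed* $L$-function, by work of Greenberg [Gr], Rohrlich [Ro] and, for prime moduli, Chinta [Ch]. A recent preprint [P] obtains it for Hecke eigenforms on $GL(2)$ in the weight aspect. For higher rank in the level aspect, see [MRY] and the positive proportion for $GL(3)$ in [WW]. I know of no published theorem of density one for a full spectral family of prime level and arbitrary degree.

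Several ideas used below are old.

- Combining averages with congruences or Galois conjugation goes back to [Gr] and [Ro].
- The use of $p$-adic interpolation to transfer non-vanishing appears in [AG] and [Ei].
- Bounding divisibility by size is the usual way to bound the index of irregularity [Ul].
- In one variable, the measures of §4 are variants of those in [Ka], [Fi] and [BK].

What is new is to interpolate at the level $q$ itself. Each zero then costs $\log q$ in the product formula, and the height of a central value is only $O(\log q)$. Moreover, different primes above $q$ lead to different twists, so that a single non-zero value produces very many others.

**Remark.** Suppose that at each non-split prime $U_v$ is a special maximal compact subgroup, hyperspecial when $\mu_v$ is unramified. Multiplicativity of local factors and the computation of §2.2 show that $\varepsilon_f$ is constant. For trivial $\sigma$ it equals the sign of the trivial representation, which is the $n$-th power of the sign of $L(s,\mu)$. So there are families in every degree $2n$ in which all signs are $+1$.

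**Remark.** The conjecture for $J_0(q)$ itself is not settled here. The method needs a family stable under twisting, and it says nothing about a single prescribed weight. Condition (1) and the splitting of $q$ are needed for the measures. The condition at $\ell$ is used only in the trace formula.

Section 2 contains the preliminaries. We prove Theorem 1.3 in §3, construct the measures in §4, prove Theorem 1.2 in §5, and deduce Theorem 1.1 in §6.

## 2 Preliminaries

Let $S_0$ contain $2$, $\ell$, a second split prime $\ell'$, and the primes ramified in $K$ or for $\mu$. Fix a $U$-stable lattice $\mathcal L\subset V$. Enlarge $S_0$ so that, outside it, $\mathcal L_v$ is self-dual with stabilizer $U_v$. We write $\mathbf E_f$ for the mean over $\mathcal F(q,0)$.

### 2.1 The standard $L$-function

We use the local factors of the doubling method, and the following facts from [LR] and [Ya]. For $f\in\mathcal F(q,a)$, the function
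$$\Lambda(f,s)=Q_f^{\,s}L_\infty(s)L(f,s),\qquad L_\infty(s)=\prod_{i=1}^n\Gamma_{\mathbf C}\Big(s+k_i+a+\frac{n+1+t}2-i\Big),$$
satisfies $\Lambda(f,s)=\varepsilon_f\Lambda(f,1-s)$, where $Q_f^2$ is the conductor. Its poles are at most simple and lie among the points $(1\pm j)/2$, $1\le j\le n$. It has finite order [GL, Thm 2], so $L(f,s)$ grows polynomially in vertical strips.

At a split prime $v=w\bar w$, the local factors are those of Godement–Jacquet for $\pi_w\otimes\mu_w$ and its dual. At a non-split prime they are multiplicative in the Langlands data, and tempered data give no pole in $\operatorname{Re}s>0$. For fixed $v$, the unitary representations with a $U_v$-fixed vector have finitely many inertial supports and bounded exponents. Hence their conductors, and the degrees and coefficients of the polynomials $L_v^{-1}$, are bounded.

Let $S\supset S_0\cup\{q\}$ be finite. For an ideal $\mathfrak a$ prime to $S$, let $T(\mathfrak a)$ be the characteristic function of the $g\in G(\mathbf A_f^S)$ whose index ideal $[\mathcal L:\mathcal L\cap g\mathcal L]$ equals $\mathfrak a$. Let $\lambda_f(\mathfrak a)$ be the eigenvalue of $\mu(\mathfrak a)N\mathfrak a^{(1-n)/2}T(\mathfrak a)$. The unramified doubling identity ([Li, §3], [Sh, §16]) reads
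$$L^S(f,s)=D^S(s)\sum_{\mathfrak a}\frac{\lambda_f(\mathfrak a)}{N\mathfrak a^{s}},\qquad D(s)=\prod_{j=0}^{n-1}L(2s+j,\kappa^{j+1}).\tag{2}$$
Its local form, applied to the trivial representation and arbitrary unramified $\mu_v$, gives
$$\deg T(\mathfrak a)\ll_\epsilon N\mathfrak a^{n-1+\epsilon},\qquad \lambda_f(\mathfrak a)\ll_\epsilon N\mathfrak a^{(n-1)/2+\epsilon}.\tag{3}$$

### 2.2 Twists

Let $K^1$ be the norm one torus. Fix a prime $\mathfrak q\mid q$, which identifies $K^1_q$ with $\mathbf Q_q^\times$. The set $\mathcal X_a$ consists of the characters $\nu$ of $K^1\backslash\mathbf A_K^1$ with $\nu_\infty(u)=u^a$ that are trivial on $1+q\mathbf Z_q$ and on the maximal compact subgroups $O_v^1$, $v\ne q$. It is a torsor under $\mathcal X_0$. The dual group $T$ of $\mathcal X_0$ lies in an exact sequence
$$1\to\mathbf F_q^\times/O_K^\times\to T\to\mathcal C\to1,$$
where $\mathcal C$ is a finite group independent of $q$.

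Twisting by $\nu\circ\det$ maps $\mathcal A(q,0)$ isomorphically onto $\mathcal A(q,a)$, and it preserves signs. Indeed, nothing changes at a non-split prime. At a split prime, the local sign is the value at $-1$ of the central character of $\pi_w\otimes\mu_w$, so it is multiplied by $\nu_v(-1)^n$. At infinity it is multiplied by $(-1)^{na}$. The product of these factors is $\nu(-1)^n=1$.

For an ideal $\mathfrak a$ prime to $q$, represented by an idele $x$ with $x_q=1$, let $[\mathfrak a]\in T$ be the class of $x/\bar x$. Then $\lambda_{f\otimes\chi}(\mathfrak a)=\chi([\mathfrak a])\lambda_f(\mathfrak a)$ for $\chi\in\mathcal X_0$.

The letter $\iota$ denotes any field isomorphism $\mathbf C\to\mathbf C_q$ inducing $\mathfrak q$ on $K$. Let $v_\iota$ be the resulting valuation, with $v_\iota(q)=1$. Since $q\nmid|T|$, we have
$$K^1\backslash\mathbf A_{K,f}^1\Big/\prod_{v\ne q}O_v^1\simeq T\times(1+q\mathbf Z_q).$$
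Let $\langle\,\cdot\,\rangle$ be the second projection. Define $\omega_\iota\in\mathcal X_1$ on finite ideles by
$$\iota(\omega_\iota(u))\,u_{\mathfrak q}=\langle u\rangle.\tag{4}$$
These values are algebraic, and $\omega_\iota$ is faithful on $\mathbf F_q^\times$. Replacing $\iota$ by $\iota s$, with $s\in\operatorname{Aut}(\mathbf C/K)$, applies $s^{-1}$ to the values. So the $\omega_\iota$ form a single Galois orbit, which is $\mathcal W$.

### 2.3 Trace formula and large sieve

Let $e$ be the idempotent of the Hecke algebra at $\ell$ that projects onto the $U_\ell$-fixed vectors of supercuspidal representations. It has compact support and is a cusp form: $\int_Ne(xuy)\,du=0$ for all $x,y$ and every proper unipotent radical $N$.

**Lemma 2.1** *Let $h$ be a test function on $G(\mathbf A_f^\ell)$. Suppose that no $\gamma\in G(\mathbf Q)$ with $\det(\gamma-1)\ne0$ has a conjugate in the support of $e\otimes h$. Then the trace of $e\otimes h$ on forms of weight $\sigma$ is a fixed constant times $h(1)$.*

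*Proof.* Apply the trace formula for a compact quotient. A remaining $\gamma\neq1$ is semisimple. Its centralizer at $\ell$ lies in the proper Levi subgroup preserving the kernel and the image of $\gamma-1$. By parabolic descent, the orbital integral of the cusp form $e$ at $\gamma$ vanishes. $\square$

For a fixed test function away from $q$, tensored with the idempotent of level $q$, the hypothesis holds when $q$ is large. Indeed $\det(\gamma-1)$ is then bounded, has bounded denominator, and is divisible by $q^n$. In particular $|\mathcal F(q,0)|\asymp q^{n^2}$.

**Proposition 2.2** *For complex numbers $x_{\mathfrak a}$ indexed by ideals prime to $S$,*
$$\mathbf E_f\Big|\sum_{N\mathfrak a\le X}x_{\mathfrak a}\lambda_f(\mathfrak a)\Big|^2\ll_\epsilon\Big(1+\frac X{q^n}\Big)^n\sum|x_{\mathfrak a}|^2N\mathfrak a^{\epsilon}.$$
*The constant does not depend on $S$.*

*Proof.* By positivity we may enlarge the family to principal level $qR$, where $R$ is a power of $\ell'$. This multiplies its size by $O(R^{n^2})$.

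Suppose that $\gamma$ contributes to the trace of $T(\mathfrak a)^*T(\mathfrak b)$. Away from $\ell$, its conjugate in the support has index ideal dividing $\bar{\mathfrak a}\mathfrak b$. So $\bar{\mathfrak a}\mathfrak b\det(\gamma^{-1}-1)$ is divisible by $(qR)^n$, up to a bounded denominator at $\ell$. Also $|\det(\gamma^{-1}-1)|\le2^n$. If this determinant is non-zero, taking norms gives $(qR)^n\ll X$.

Choose $R^n\asymp1+X/q^n$ large enough to exclude this. The $T(\mathfrak a)$ have disjoint supports, so Lemma 2.1 and (3) give the result. $\square$

### 2.4 Theta lifts

Let $W$ be a definite hermitian space of dimension $n$, and $M=\operatorname{Hom}_K(V,W)$. Let $\rho$ be the Weil representation of $G(\mathbf A)\times U(W)(\mathbf A)$ on $\mathcal S_\infty\otimes\mathcal S_f$, with theta distribution $\theta$. We split it by means of $\mu$ [HKS]. The normalization is such that, at a split place, $g$ acts on functions on $\operatorname{Hom}(V_w,W_w)$ by $\mu_w(\det g)|\det g|^{n/2}\phi(xg)$. The lift of a function $F$ is
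$$\theta(F,\phi)(h)=\int_{G(\mathbf Q)\backslash G(\mathbf A)} F(g)\,\theta(\rho(g,h)\phi)\,dg.$$

In the Fock model, $\mathcal S_\infty$ consists of polynomials in $n^2$ variables. By [KV], condition (1) says that $(\sigma\otimes\mathcal S_\infty)^{G(\mathbf R)}\ne0$ for a suitable sign of $W$. We always take this sign.

Fix an orthonormal basis $(e_r)$ of $\sigma$ and an orthonormal basis of this space of invariants, both defined over $\overline{\mathbf Q}$. Write the invariants as $\sum_r e_r\otimes P_r$. The $P_r$ are homogeneous of one degree. If $\Delta\in\mathcal S_\infty$ is the determinant, then $\sum e_r\otimes\Delta^aP_r$ is invariant for the weight $\sigma\otimes\det^a$.

The space $M\otimes\mathbf Q_q$ is the sum of two Lagrangian spaces of $n\times n$ matrices, one for each prime above $q$. We realize $\mathcal S_q$ on the one, called $Y$, that is specified in §4.2. Let $Y_0\subset Y$ be the integral matrices, and $y_1\in Y_0$ a matrix invertible modulo $q$. A fixed $\phi\in\mathcal S_f$ has the form $\phi^q\otimes1_{Y_0}$ for large $q$. Put $\phi[q]=\phi^q\otimes1_{y_1+qY_0}$.

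Fix representatives $g_i$ of $G(\mathbf Q)\backslash G(\mathbf A_f)/U$, supported at finitely many primes, with finite stabilizers $\Gamma_i$. Fix likewise representatives $h_j$ for $U(W)$ and a level fixing $\phi$. Given a finite set $\mathcal D$ of pairs $(W,\phi)$, let $\Theta_af$ be the vector with coordinates
$$c_{W,a}\sum_{i,r}\frac1{|\Gamma_i|}\sum_{k\in GL_n(\mathbf F_q)}f(e_r)(g_ik)\ \theta\big(\Delta^aP_r\otimes\rho(g_ik,h_jk')\phi[q]\big).\tag{5}$$
The coordinates are indexed by $\mathcal D$, the basis of invariants, $j$, and $k'\in GL_n(\mathbf F_q)$. The non-zero constants $c_{W,a}$ are fixed in §4.2.

We regard $\Theta_a$ as a matrix acting on the coordinates $f(e_r)(g_ik)$. Its adjoint $\Theta_a^*$ is taken for the sums of squares weighted by the inverse orders of the stabilizers. Let $\mathcal A_\pi\subset\mathcal A(q,a)$ be the $\pi$-isotypic subspace.

**Lemma 2.3** *There is a choice of $\mathcal D$, independent of $q$, with the following properties.*

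(a) *$\Theta_a^*\Theta_a$ preserves each $\mathcal A_\pi$.*

(b) *If $\Theta_a$ is non-zero on $\mathcal A_\pi$, then $L(\pi,1/2)\ne0$.*

(c) *If $a=0$ and $L^*(\pi,1/2)\ne0$, then $\Theta_0$ is non-zero on $\mathcal A_\pi$.*

*Proof.* By the Siegel–Weil formula [Ic], the inner product $\langle\theta(F,\phi),\theta(F',\phi')\rangle$ is a non-zero constant times the value at $s=0$ of the doubling integral
$$Z(s)=\int_{G(\mathbf A)}\Phi_s(g,1)\langle gF,F'\rangle\,dg .$$
Here $\Phi_s$ is a holomorphic section with $\Phi_0(g,1)=\langle\rho(g)\phi,\phi'\rangle$. The integral vanishes when $F$ and $F'$ lie in non-isomorphic representations. This gives (a).

Each local integral divided by $L_v(s+1/2)$ is holomorphic [Ya, Thm 5.2], and $D(1/2)\neq0$. This gives (b).

For (c), at each $v\in S_0$ take the section supported on the open orbit with $\Phi_s(g,1)=1_{U_v}(g)$. At $q$, the function $1_{y_1+qY_0}$ gives a multiple of the analogous section for $U(q)$. At infinity use one of the $P_r$, and elsewhere the spherical sections. For a suitable $F=F'=f(e_r)$, the value $Z(0)$ is then a non-zero multiple of $L^*(\pi,1/2)$.

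By [KS], each of the fixed sections $\Phi_{v,0}$, $v\in S_0$, is a finite sum of Siegel–Weil sections attached to local spaces of dimension $n$. An incoherent collection of local spaces contributes nothing, because its Eisenstein series vanishes at $s=0$ (see [Ta], [Ya]). The coherent collections supply finitely many pairs $(W,\phi)$, independent of $q$ and $\pi$. One of them gives a non-zero lift. $\square$

## 3 Existence of a non-vanishing twist

We prove Theorem 1.3. Let $S$ consist of $S_0$, $q$, and the primes up to a parameter $y$. We let $q\to\infty$ first and $y\to\infty$ afterwards. Unless stated otherwise, constants in this section may depend on $y$ and on the bound for the index of $H$.

### 3.1 Technical lemmas

**Lemma 3.1** *The number of ideals $\mathfrak b$ prime to $q$ with $N\mathfrak b\le x$ and $[\mathfrak b]\in H^\perp$ is $O(x^{1/2}+x/q)$. For some fixed $\delta\in(0,1/4)$, those with $N\mathfrak b\le q^{2\delta}$ satisfy $\mathfrak b=\bar{\mathfrak b}$.*

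*Proof.* Write $\mathfrak b=\xi\mathfrak c$, with $\mathfrak c$ in a fixed set of class representatives. The group $H^\perp$ has bounded order, so $\xi/\bar\xi$ lies in boundedly many classes modulo $\mathfrak q$. Each class confines $\xi$ to a sublattice of index $q$ in $\mathfrak c^{-1}$. This gives the count.

For a bounded $m\geq1$ we can write $\mathfrak b^m=(\xi)$ with $\xi\equiv\bar\xi\pmod{\mathfrak q}$. If $4N\mathfrak b^m<q$, this forces $\xi=\bar\xi$. $\square$

**Lemma 3.2** *Let $v$ be a fixed non-split prime. The proportion of $f\in\mathcal F(q,0)$ for which $L_v(f,s)$ has a pole in $\operatorname{Re}s>1/4$ tends to $0$.*

*Proof.* Shrink $U_v$ to a subgroup $J$ that is normal in a special maximal compact subgroup and has Iwahori factorizations. Such a pole means that the leading Langlands exponent of $\pi_v$ exceeds $1/4$.

Take the corresponding maximal parabolic subgroup $P$, one of finitely many, and the standard contracting central element $z$ of its Levi subgroup. By [Ca, §4.1], the operator $h=e_Jze_J$ has an eigenvalue on $\pi_v^J$ of modulus at least $v^{1/4}\delta_P(z)^{1/2}$.

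In the regular representation, $h^r=e_Jz^re_J$ has norm $\ll r^{O(1)}\delta_P(z)^{r/2}$, by Harish-Chandra's bound for $\Xi$. We can therefore fix $r$ such that $\|\pi_v(h^r)\|\ge2\|h^r\|_{\rm reg}$ for all these $\pi_v$.

Consider the eigenvalues of $(h^r)^*h^r$ on the forms with level $J$ at $v$. By Lemma 2.1, for fixed $m$ and large $q$, the mean of their $m$-th powers is at most $\|h^r\|_{\rm reg}^{2m}$. So a proportion at most $4^{-m}$ of them reach $4\|h^r\|^2_{\rm reg}$. The dimensions of the $\pi_v^J$ are bounded, by Bernstein's theorem. Letting $m\to\infty$ proves the lemma. $\square$

### 3.2 Expression of the central value

Call $\chi\in\mathcal X_0$ *exceptional* for $f$ if the cuspidal support of $(\pi_f\otimes\chi)_{\mathfrak q}$ contains an unramified character. There are $O(1)$ such $\chi$. For the others, the component at $\mathfrak q$ has depth zero, trivial $L$-factor and conductor exponent $n$. Thus $Q_{f\otimes\chi}$ has a common value $Q\asymp q^n$.

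Put
$$P(s,\chi)=\prod_{v\in S,\ v\ne q}L_v(f\otimes\chi,s)^{-1},\qquad \gamma(w)=\frac{L_\infty(\frac12+w)}{L_\infty(\frac12)}\prod_{j=1}^n\Big(1-\frac{4w^2}{j^2}\Big).$$
For every $\chi$, define
$$I(f,\chi)=\frac1{2\pi i}\int_{(n+1)}Q^w\gamma(w)P(\tfrac12-w,\chi)L^S(f\otimes\chi,\tfrac12+w)\frac{dw}w .$$
If $\varepsilon_f=+1$, the function $\Lambda(f\otimes\chi,s)P(s,\chi)P(1-s,\chi)$ is invariant under $s\mapsto1-s$. A contour shift gives, for non-exceptional $\chi$,
$$2I(f,\chi)=P(\tfrac12,\chi)L^S(f\otimes\chi,\tfrac12).\tag{6}$$

Insert (2) into $I(f,\chi)$. The terms with $N\mathfrak a>X=q^{n+\epsilon}$ are negligible, by (3) and a shift far to the right. For the others, move to $\operatorname{Re}w=\epsilon$. Proposition 2.2 gives $\mathbf E_f|I(f,\chi)|^2\ll q^{O(\epsilon)}$.

Summing over $\chi$, we find that $\max_\chi|I(f,\chi)|\le q^{3/4}$ for almost all $f$. Since $|H|\gg q$, the exceptional characters then contribute $O(q^{-1/4})$ to
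$$I(f)=\frac1{|H|}\sum_{\chi\in H}I(f,\chi).$$
By (6), it suffices to show that $|I(f)|\gg1$ outside a proportion $O(y^{-1/2})+o(1)$ of the forms, with the constant in $O(y^{-1/2})$ independent of $y$.

### 3.3 The mean over $H$

Write
$$P(s,\chi)=P_0(s)\sum_{\mathfrak d}c(\mathfrak d)\chi([\mathfrak d])N\mathfrak d^{-s},$$
where $P_0$ comes from the non-split primes and the sum from the split ones. The ideals $\mathfrak d$ and their coefficients are bounded. The function $c$ is multiplicative, and unitarity gives $c(\bar{\mathfrak d})=\overline{c(\mathfrak d)}$. Averaging over $H$ keeps the terms with $[\mathfrak{ad}]\in H^\perp$.

First consider $q^\delta<N\mathfrak a\le X$, on the line $\operatorname{Re}w=\epsilon$. By Proposition 2.2 and Lemma 3.1, these terms have mean square
$$\ll q^{O(\epsilon)}\max_{\mathfrak d}\sum_{\substack{q^\delta<N\mathfrak a\le X\\ [\mathfrak{ad}]\in H^\perp}}\frac1{N\mathfrak a}\ll q^{-\delta/2+O(\epsilon)}.$$
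They are therefore $o(1)$ for almost all $f$.

For $N\mathfrak a\le q^\delta$, Lemma 3.1 shows that the surviving terms are exactly those with $\mathfrak d=\bar{\mathfrak d}$ and $\mathfrak a=(m)$, where $m$ is a positive integer. Move to $\operatorname{Re}w=-1/4$. By (3), the new integral is $O(q^{-n/8})$. The residue at $0$ is
$$D^S(\tfrac12)\,P_0(\tfrac12)\Big(\prod_{v=w\bar w}\sum_{j\ge0}\frac{|c(w^j)|^2}{v^j}\Big)\sum_{m\le q^{\delta/2}}\frac{\lambda_f((m))}m .$$

The first factor is $\gg1$. The second is $\gg1$ in modulus for almost all $f$, by Lemma 3.2. The third is at least $1$. In the last, $m=1$ or $m>y$, so Proposition 2.2 gives
$$\mathbf E_f\Big|\sum_m\frac{\lambda_f((m))}m-1\Big|^2\ll y^{-1/2},$$
with a constant independent of $y$. Chebyshev's inequality completes the proof of Theorem 1.3. $\square$

## 4 Theta measures

### 4.1 Values at torsion points

Let $\tau\in K$ have imaginary part $y>0$, and put $e(x)=e^{2\pi ix}$. Define
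$$\vartheta(z)=e^{\pi z^2/2y}\sum_{m\in\frac12+\mathbf Z}e\Big(\frac{m^2\tau}2+mz+\frac m2\Big),\qquad R_wF(z)=e^{-\pi(z\bar w+|w|^2/2)/y}F(z+w).$$
For $w=u\tau+v$ with $u,v\in\mathbf Q$, a direct calculation gives
$$R_w\vartheta(z)=e^{\pi z^2/2y}\sum_me\Big(\frac{(m+u)^2\tau}2+(m+u)z+\Big(m+\frac u2\Big)v+\frac m2\Big).\tag{7}$$
This is locally constant in $w$ for the finite adelic topology, so it makes sense for $w\in\mathbf A_{K,f}$. The *order* of $w$ means its order modulo $\widehat{\mathbf Z}\tau+\widehat{\mathbf Z}$. With $\eta$ the Dedekind function, define $b_j(w)$ by
$$R_w\vartheta(z)=\eta(\tau)\sum_{j\ge0}b_j(w)\frac{(2\pi i\,\eta(\tau)^2z)^j}{j!}.$$

**Lemma 4.1** *There is an integer $N_0\geq1$, depending only on $\tau$, with the following properties.*

(a) *If the order of $w$ divides $N$, then $(N_0N)^jb_j(w)$ is an algebraic integer. All conjugates of $b_j(w)$ are $O_j(1)$.*

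(b) *Let $q\nmid N_0$. Let $w_0$ have order $N=q^R>1$, and let $w=xw_0+w'$ with $x\in\mathbf Z$ and $w'_q=0$. At every prime above $q$,*
$$N^jb_j(w)\equiv\Big(\frac{xNb_1(w_0)}{b_0(w_0)}\Big)^jb_0(w)\pmod{q^{R-j}},$$
*and $q/b_0(w_0)$ is integral.*

*Proof.* Let $\tau$ vary, with $(u,v)$ fixed. In (7), replace the factor $e^{\pi z^2/2y}$ by $e^{\pi^2E_2(\tau)z^2/6}$, and let $g_{j,u,v}(\tau)$ be the coefficients that replace the $b_j$.

By the homogeneity of the Weierstrass $\sigma$-function, these are modular functions, holomorphic on the upper half-plane. An element $\gamma\in SL_2(\mathbf Z)$ replaces $(u,v)$ by $(u,v)\gamma$ and multiplies by $\psi(\gamma)^{1-j}$, where $\psi$ is the multiplier of $\eta^2$.

By (7), the Fourier coefficients of $(24N)^jg_{j,u,v}$ are algebraic integers. This set of functions is stable, up to roots of unity, under $SL_2(\mathbf Z)$ and under Galois conjugation of the coefficients. So they are integral over $\mathbf Z[J]$, where $J$ is the modular invariant [KL, Ch. 2].

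It also follows that the conjugates of $g_{j,u,v}(\tau)$ are roots of unity times values $g_{j,u',v'}(\tau')$, with $J(\tau')$ conjugate to $J(\tau)$. The Gaussian decay in (7) bounds these uniformly in $(u',v')$.

Put $\mathfrak e=(E_2(\tau)-3/\pi y)/\eta(\tau)^4$, which is algebraic [Ma, App. 1]. Then
$$b_j(w)=\sum_{2i\le j}\frac{j!}{i!\,(j-2i)!}\Big(\frac{\mathfrak e}{24}\Big)^ig_{j-2i,u,v}(\tau).$$
This proves (a).

For (b), we have $N(m+u)\equiv xNu_0\pmod N$ locally at $q$. Hence, at every cusp, the Fourier coefficients of
$$N^j\big(g_{j,u,v}\,g_{0,u_0,v_0}^{\,j}-x^jg_{1,u_0,v_0}^{\,j}\,g_{0,u,v}\big)$$
are divisible by $N$ locally at $q$. So is its value at $\tau$.

The function $g_{0,u_0,v_0}$ is a Siegel function. At each cusp, its product expansion has leading coefficient a root of unity times $1$ or $1-\zeta$, with $\zeta\ne1$ of $q$-power order. Thus $q/g_{0,u_0,v_0}$ is integral over $\mathbf Z[J]$. Finally $N^jb_j\equiv N^jg_j(\tau)\pmod N$, and (b) follows. $\square$

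### 4.2 Construction of the measures

In this subsection, embed $K$ in $\mathbf C$ through the complex structure of the Fock model. Let $\mathfrak p\in\{\mathfrak q,\bar{\mathfrak q}\}$ be the prime that all the $\iota$ then induce, and put $Y=M\otimes_KK_{\bar{\mathfrak p}}$.

Decompose $M$ into $n^2$ orthogonal lines. Identify each with $K$, with a lattice $\mathbf Z\tau_i+\mathbf Z$ that is self-dual for the symplectic form. In the standard realization by theta functions [Mum], the space $\mathcal S_f$ is spanned by the products $\prod_iR_{w_i}\vartheta_{\tau_i}(z_i)$, and
$$\theta(P\otimes\phi)=\big(P(\partial/\partial z)\phi\big)(0).$$

Call $\phi$ *algebraic* if it is a $\overline{\mathbf Q}$-combination of these products. Up to one scalar, these are the $\overline{\mathbf Q}$-valued functions in a Schrödinger model. So they are stable under $\rho(g,h)$ for finite adelic $g,h$. By linearity we may take all $\phi$ in $\mathcal D$ to be algebraic.

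Put $\Omega=2\pi i\,\eta(\tau_1)^2$. The ratios $\eta(\tau_i)/\eta(\tau_1)$ are algebraic. For homogeneous $P$ and compact open $B\subset Y_0$, set
$$m_{P,\phi}(B)=\frac{\theta(P\otimes\phi^q\otimes1_B)}{\Omega^{\deg P}\prod_i\eta(\tau_i)} .$$
We take $c_{W,a}$ in (5) to be the inverse of this denominator for $P=\Delta^aP_r$.

**Proposition 4.2** *Let $P$ and $\phi$ be algebraic, and let $q$ be large in terms of them.*

(a) *For every $\iota$, the distribution $\iota m_{P,\phi}$ has integral values.*

(b) *The numbers $m_{P,\phi}(y+qY_0)$ are algebraic. Their conjugates and a common denominator are at most $q^{c(1+\deg P)}$, where $c$ depends only on $M$.*

(c) *There is a non-zero polynomial $\Delta^\iota$ on $Y$, with $\Delta^\iota(ky)=(\det k)_{\mathfrak q}\,\Delta^\iota(y)$ for $k\in G(\mathbf Q_q)$, such that for all $j\ge0$*
$$\iota m_{\Delta^jP,\phi}=(\Delta^\iota)^j\,\iota m_{P,\phi}.$$

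*Proof.* The distributions are linear combinations of products over the lines, so we begin with one line. Write $m_j$ for the distribution attached to the monomial of degree $j$ and to $\phi=R_w\vartheta$, where $w_q=0$.

**An explicit formula.** Fix an integer $F\geq1$ such that $\mathbf Z+FO_K$ stabilizes $\mathbf Z\tau+\mathbf Z$. For some $k\geq1$ independent of $q$, we have $\mathfrak p^k=(\varpi)$ with $\varpi\equiv1\pmod F$. Put $\alpha=\varpi/\bar\varpi$.

The rational symplectic map $\alpha^{-1}$ lifts to the metaplectic group and fixes $\theta$. Rotations act on the Fock monomials with weights $j+1/2$. So the finite part of this lift acts by
$$\phi(z)\longmapsto\pm\alpha^{1/2}\phi(\alpha z).$$

Away from $q$, the lift lies in a compact group preserving the lattice and the odd characteristic. It therefore multiplies $\vartheta^q$ by a root of unity. At $q$ it acts by a unitary dilation, taking $1_{\mathbf Z_q}$ to a root of unity times $q^{k/2}1_{q^k\mathbf Z_q}$.

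Since $\alpha^{1/2}q^{-k/2}=\pm\bar\varpi^{-1}$, the vector $\vartheta^q\otimes1_{N\mathbf Z_q}$, with $N=q^{kr}$, is the function $\zeta_r\bar\varpi^{-r}\vartheta(\alpha^rz)$. Here $\zeta_r$ is a root of unity. Translating, we obtain for $x\in\mathbf Z$
$$m_j(x+N\mathbf Z_q)=\zeta_r\,\bar\varpi^{-r}\alpha^{rj}\,b_j\big(\alpha^r(w+xy_*)\big),\tag{8}$$
where $y_*$ is a generator of $Y_0$.

Now $\bar\varpi$ is a unit for $v_\iota$, and $\alpha^r=N/\bar\varpi^{2r}$. The order of $\alpha^r(w+xy_*)$ divides $N$ times a fixed integer. Lemma 4.1(a) gives assertion (a). Summing (8) with $r=1$ over $q^{k-1}$ classes gives (b).

**Moments.** Apply Lemma 4.1(b) with $w_0=\alpha^ry_*$. Under $\iota$ we get
$$m_j(x+N\mathbf Z_q)\equiv(\Omega_rx)^j\,m_0(x+N\mathbf Z_q)\pmod{q^{kr-j}},\qquad\Omega_r=\alpha^r\frac{b_1(w_0)}{b_0(w_0)}.$$
The $\Omega_r$ are bounded and independent of $w$. Taking Riemann sums,
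$$m_j(B)=\lim_{r}\ \Omega_r^j\int_Bx^j\,dm_0 .$$
For $w=0$ we have $m_1(\mathbf Z_q)=b_1(0)\ne0$. So $\Omega_r$ converges to a non-zero limit $\Omega_\infty$, and $m_j=(\Omega_\infty x)^jm_0$ for all $w$.

**Equivariance.** In $n^2$ variables it follows that $\iota m_{P,\phi}=P^\iota\,\iota m_{1,\phi}$ for all $P$ and all $\phi^q$. The map $P\mapsto P^\iota$ is induced by an invertible linear substitution.

No non-zero linear form annihilates all the measures $m_{1,\phi}$. To see this, take $w_i=0$ in one coordinate, where $m_0$ then has mass zero and non-zero first moment. In the other coordinates take $w$ with $b_0(w)\ne0$.

The distribution $\theta$ is invariant under $G(\mathbf Q)$. By the preceding paragraph, the substitution therefore commutes with the linear action of every $q$-integral $\gamma\in G(\mathbf Q)$. These elements are Zariski dense, and $\gamma\Delta=(\det\gamma)^{-1}\Delta$. This proves (c). $\square$

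## 5 Counting the zeros

Let $\pi$ occur in $\mathcal A(q,0)$. Let $\mathcal N(\pi)$ be the set of $\nu\in\mathcal X_a$, $a\ge0$, such that $\Theta_a$ is non-zero on $\mathcal A_{\pi\otimes\nu}$. By Lemma 2.3, Theorem 1.2 follows from the case $\nu=1$ of the next statement.

**Proposition 5.1** *There is a constant $C_1$ with the following property. Let $b\ge0$, and let $q$ be large in terms of $b$. For every $\pi$ and every $\nu\in\mathcal N(\pi)\cap\mathcal X_b$,*
$$\frac1{|\mathcal W|}\sum_{\omega\in\mathcal W}|\{j\ge1:\ \nu\omega^j\notin\mathcal N(\pi)\}|\le C_1(b+1).$$

*Proof.* By Lemma 2.3(a), the operator $\Theta_b^*\Theta_b$ has an eigenvector $f\in\mathcal A_{\pi\otimes\nu}$ with eigenvalue $\xi\ne0$.

The matrix $\Theta_b$ has size $O(q^{n^2})$. Up to fixed rational factors, its entries are values covered by Proposition 4.2(b). Hence there are a positive integer $d$ and a constant $c_1$, the latter independent of $b$ and $q$, such that:

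- $d\,\Theta_b^*$ has algebraic integer entries;
- $d\xi$ is an algebraic integer whose conjugates are all at most $q^{c_1(b+1)}$.

Fix $\iota$. For a vector, let $v_\iota$ denote the least valuation of its coordinates. The equation $d\xi f=d\,\Theta_b^*(\Theta_bf)$ gives
$$v_\iota(\Theta_bf)-v_\iota(f)\le v_\iota(d\xi).\tag{9}$$

Choose a coordinate of $\Theta_bf$ of least valuation. By (5) and Proposition 4.2(a), its image under $\iota$ has the form
$$\sum_{i,r}\int_{GL_n(\mathbf Z_q)}\iota f(e_r)(g_ik)\,dm_{i,r}(ky_0),$$
where the $m_{i,r}$ are integral measures and $y_0$ is an invertible matrix.

Write $\langle\det g\rangle=(1+q)^{l(g)}$. Insert the factor $(1+X)^{l(g_ik)}$ into the integral. This gives a power series $F(X)$ whose coefficients have valuation at least $v_\iota(f)$. Its constant term has valuation $v_\iota(\Theta_bf)$.

By (4) and Proposition 4.2(c), the same coordinate of $\Theta_{b+j}(f\otimes\omega_\iota^j)$ has image
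$$\Delta^\iota(y_0)^j\,F\big((1+q)^j-1\big).$$
Here $\Delta^\iota(y_0)\neq0$, since $y_0$ lies in the open orbit. So each $j$ with $\nu\omega_\iota^j\notin\mathcal N(\pi)$ gives a zero $x_j=(1+q)^j-1$ of $F$.

These zeros are distinct and have valuation at least $1$. Division by $X-x_j$ preserves the lower bound on the valuations of the coefficients. Comparing constant terms and using (9), we obtain
$$|\{j\ge1:\ \nu\omega_\iota^j\notin\mathcal N(\pi)\}|\le v_\iota(d\xi).$$

Let $E/K$ be a finite Galois extension containing $\xi$ and the values on finite ideles of the characters in $\mathcal W$. Replace $\iota$ by $\iota s$, where $s$ runs over extensions to $\mathbf C$ of the elements of $\operatorname{Gal}(E/K)$. Then $\omega_{\iota s}$ is uniformly distributed in $\mathcal W$. The mean of the right side is
$$\frac{v_{\mathfrak q}(N_{E/K}\,d\xi)}{[E:K]}\le\frac{\log|N_{E/\mathbf Q}\,d\xi|}{[E:K]\log q}\le2c_1(b+1).\qquad\square$$

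## 6 Proof of the main theorem

### 6.1 Distribution of the characters

Let $A,B\ge1$ be integers. In this section
$$b\in\{1,\dots,B\},\qquad j\in\{1,\dots,A\},\qquad\omega,\omega'\in\mathcal W$$
are independent and uniformly distributed, and $\mathbf E$ denotes expectation. We use two elements of $\mathcal W$ because $\mathcal W$ can be sparse in $\mathcal X_1$ when $q-1$ has many prime factors.

**Lemma 6.1** *Given $B$ and $\delta>0$, there is a subgroup $H\subset\mathcal X_0$, of index bounded in terms of $B$ and $\delta$, with the following property. For every $A$, every $\chi\in H$ and every function $Z$ with values in $[0,1]$,*
$$\big|\mathbf E\,Z(\chi\omega^b\omega'^j)-\mathbf E\,Z(\omega^b\omega'^j)\big|\le\delta .$$

*Proof.* For $u\in T$, put $c(u)=|\mathbf E\,\omega(\tilde u)|$, where $\tilde u$ is a finite idele lifting $u$. This does not depend on the lift. We claim that
$$c(u)\ll(\operatorname{ord}u)^{-3/4}.\tag{10}$$

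Let $h=|\mathcal C|$. Choose $\tilde u=u_0x$, where $x\in\mathbf Z_q^\times$ and $u_0$ lies in a fixed set of representatives of $\mathcal C$. Then $u_0^h$ is a fixed $\alpha\in K^1$ times a unit idele. Hence $\omega(\tilde u)=\alpha^{-1/h}\zeta$, where $\zeta$ is a root of unity of some order $m$. Since $\omega$ is faithful on $\mathbf F_q^\times$, we have $m\ge\operatorname{ord}(u)/h$.

Now average $\zeta$ over its conjugates over a fixed number field containing $K$ and all the $\alpha^{1/h}$. The result is $1/\varphi(m)$ times a sum of boundedly many Gauss sums, attached to characters of bounded conductor. So it is $O(1/\varphi(m))$. This proves (10).

Let $H$ be the annihilator of the elements of $T$ of order at most $D_0$. Its index is bounded in terms of $D_0$. Fix $b$ and $j$. By Cauchy–Schwarz and Parseval, the square of the $\ell^1$-distance between the two distributions is at most
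$$4\sum_{\operatorname{ord}u>D_0}c(u^b)^2c(u^j)^2 .$$

The group $T$ has $O(d)$ elements of order $d$. Moreover, uniformly in $A$,
$$\mathbf E\Big(\frac{(j,d)}d\Big)^{3/2}\le\sum_{d'\mid d}\frac1{d'}\Big(\frac{d'}d\Big)^{3/2}\ll d^{-3/4}.$$
So the mean square distance is $\ll_B\sum_{d>D_0}d^{-5/4}$. It suffices to take $D_0$ large. $\square$

### 6.2 Conclusion

Fix $B$ and $\delta>0$, take $H$ from Lemma 6.1, and let $q$ be large. By Theorem 1.3 and Lemma 2.3(c), we may discard a proportion at most $\delta$ of $\mathcal F(q,0)$ so that every remaining $f$ of sign $+1$ has a character $\chi\in H\cap\mathcal N(\pi_f)$.

For such an $f$, let $Z_f$ be the characteristic function of the complement of $\mathcal N(\pi_f)$. Proposition 5.1 applied to $\chi$ gives
$$\mathbf E\,Z_f(\chi\omega^b)\le\frac{C_1}B.$$
Whenever $\chi\omega^b\in\mathcal N(\pi_f)$, apply the proposition again, to this character. We get
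$$\mathbf E\,Z_f(\chi\omega^b\omega'^j)\le\frac{C_1}B+\frac{C_1(B+1)}A .$$
By Lemma 6.1, we may remove $\chi$ at the cost of $\delta$.

For fixed $b,j,\omega,\omega'$, twisting by $\omega^b\omega'^j$ identifies $\mathcal A(q,0)$ with $\mathcal A(q,b+j)$ and preserves signs. If $L(f\otimes\nu,1/2)=0$, then $Z_f(\nu)=1$ by Lemma 2.3(b). Averaging over $f$ therefore gives
$$\mathbf E\,\beta(q,b+j)\le\frac{C_1}B+\frac{C_1(B+1)}A+2\delta .$$
The shift by $b$ changes the mean over $j$ by at most $B/A$. Hence
$$\frac1A\sum_{a=1}^A\beta(q,a)\le\frac{C_1}B+\frac{(C_1+1)(B+1)}A+2\delta$$
for every $A$, as soon as $q$ is large in terms of $B$ and $\delta$.

Take $B=\lceil\min(\sqrt A,1/\delta)\rceil$. Only finitely many values of $B$ occur for a given $\delta$. So the mean is $O(A^{-1/2}+\delta)$ for $q\ge q_0(\delta)$, uniformly in $A$. This proves Theorem 1.1. $\square$

## References

[AG] A. Ash, D. Ginzburg, *$p$-adic $L$-functions for $GL(2n)$*, Invent. Math. 116 (1994).

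[BK] K. Bannai, S. Kobayashi, *Algebraic theta functions and the $p$-adic interpolation of Eisenstein–Kronecker numbers*, Duke Math. J. 153 (2010).

[Br] A. Brumer, *The rank of $J_0(N)$*, Astérisque 228 (1995).

[Ca] W. Casselman, *Introduction to the theory of admissible representations of $p$-adic reductive groups*, notes, 1995.

[Ch] G. Chinta, *Analytic ranks of elliptic curves over cyclotomic fields*, J. reine angew. Math. 544 (2002).

[Ei] E. Eischen, *Applications of nonarchimedean developments to archimedean nonvanishing results for twisted $L$-functions*, arXiv:1708.04026.

[Fi] T. Finis, *The $\mu$-invariant of anticyclotomic $L$-functions of imaginary quadratic fields*, J. reine angew. Math. 596 (2006).

[GL] S. Gelbart, E. Lapid, *Lower bounds for $L$-functions at the edge of the critical strip*, Amer. J. Math. 128 (2006).

[Gr] R. Greenberg, *On the Birch and Swinnerton-Dyer conjecture*, Invent. Math. 72 (1983).

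[HKS] M. Harris, S. Kudla, W. Sweet, *Theta dichotomy for unitary groups*, J. Amer. Math. Soc. 9 (1996).

[Ic] A. Ichino, *On the Siegel–Weil formula for unitary groups*, Math. Z. 255 (2007).

[ILS] H. Iwaniec, W. Luo, P. Sarnak, *Low lying zeros of families of $L$-functions*, Publ. Math. IHÉS 91 (2000).

[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic $L$-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).

[Ka] N. Katz, *$p$-adic interpolation of real analytic Eisenstein series*, Ann. of Math. 104 (1976).

[KL] D. Kubert, S. Lang, *Modular Units*, Springer, 1981.

[KM] E. Kowalski, P. Michel, *Sur les zéros des fonctions $L$ automorphes de grand niveau*, arXiv preprint, 1997.

[KS] S. Kudla, W. Sweet, *Degenerate principal series representations for $U(n,n)$*, Israel J. Math. 98 (1997).

[KV] M. Kashiwara, M. Vergne, *On the Segal–Shale–Weil representations and harmonic polynomials*, Invent. Math. 44 (1978).

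[Li] J.-S. Li, *Non-vanishing theorems for the cohomology of certain arithmetic quotients*, J. reine angew. Math. 428 (1992).

[LR] E. Lapid, S. Rallis, *On the local factors of representations of classical groups*, in Automorphic Representations, $L$-functions and Applications, de Gruyter, 2005.

[Ma] D. Masser, *Elliptic Functions and Transcendence*, Lecture Notes in Math. 437, 1975.

[MRY] P. Michel, D. Ramakrishnan, L. Yang, *Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values*, arXiv:2309.08490.

[Mu] M. R. Murty, *The analytic rank of $J_0(N)(\mathbf Q)$*, CMS Conf. Proc. 15 (1995).

[Mum] D. Mumford, *Tata Lectures on Theta III*, Birkhäuser, 1991.

[P] *Proportion of Hecke eigenforms with nonzero central $L$-values II*, arXiv:2612.44072.

[Ro] D. Rohrlich, *On $L$-functions of elliptic curves and anticyclotomic towers*, Invent. Math. 75 (1984).

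[Sh] G. Shimura, *Euler Products and Eisenstein Series*, CBMS 93, 1997.

[Ta] V. Tan, *Poles of Siegel Eisenstein series on $U(n,n)$*, Canad. J. Math. 51 (1999).

[Ul] S. Ullom, *Upper bounds for $p$-divisibility of sets of Bernoulli numbers*, J. Number Theory 12 (1980).

[WW] H. Wang, S. Wang, *Non-vanishing of central $GL_3$ $L$-values in the level aspect*, arXiv:2611.17891.

[Ya] S. Yamana, *$L$-functions and theta correspondence for classical groups*, Invent. Math. 196 (2014).
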